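# Gradient flow and the ergodic hypothesis on closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Contents.** 1 Introduction. 2 Background in ergodic theory. 3 Gradient flow and filling of projective varieties. 4 Ergodic Hamiltonian on an ellipsoid. 5 Filling of a general symplectic manifold. 6 Partially hyperbolic energy levels. 7 Accessibility and the ergodic hypothesis. 8 The remaining case.

## 1 Introduction

We use the gradient flow of a degeneration to construct Hamiltonian systems that satisfy the ergodic hypothesis on smooth projective varieties. A second construction gives such systems on every closed symplectic manifold of dimension at least six.

The problem comes from statistical mechanics. A Hamiltonian flow conserves energy, and the ergodic hypothesis asks that it conserve nothing else: on each regular energy level the flow should be ergodic for the Liouville measure. Markus and Meyer [MM] showed that this fails for generic smooth Hamiltonians. A question of existence remains. Which closed symplectic manifolds carry at least one Hamiltonian that satisfies the hypothesis?

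Without the symplectic constraint there is no obstruction, since every closed manifold of dimension at least three has an ergodic volume preserving flow [HPT]. Geodesic flows in negative curvature are Hamiltonian examples, but their phase space is not closed. The basic examples on closed manifolds are due to Katok [K], who applied the conjugation method of [AK] to a Hamiltonian torus action. That method needs a circle action (see [LS]), and most symplectic manifolds have none. The perturbative results of [NP, P] concern large transitive sets and non-local ergodic measures. We know of no earlier example on a closed manifold of dimension at least four without a Hamiltonian circle action, such as a K3 surface or a quintic threefold.

**Remark:** We require ergodicity on the whole level. To get it on each component, one can cover almost all of the manifold by countably many disjoint copies of Katok's example. The label of the copy is then a second first integral.

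**Theorem 1.1.** *Let $(M,\omega)$ be a closed connected symplectic manifold. If $\dim M=4$, assume that $[\omega]$ is proportional to a rational class. Then there is a smooth function $H:M\to\mathbb R$ such that:*

*(i) the only critical values of $H$ are its maximum and minimum, and both are attained on null sets;*

*(ii) every regular level of $H$ is connected, and the Hamiltonian flow on it is ergodic for the Liouville measure.*

*In particular, every measurable first integral is almost everywhere a function of $H$.*

**Theorem 1.2.** *Let $M$ be a smooth connected projective variety of complex dimension $n\ge2$, with a Kähler form of rational class. Then $H$ can be chosen so that its regular levels are the images, under one symplectic embedding, of strictly convex spheres in $\mathbb C^n$.*

The projective case uses an idea of Ruan's [R]. He takes a torus fibration that is evident on a singular limit of a Calabi–Yau hypersurface, and carries it to the smooth hypersurface by the flow of $\nabla f/|\nabla f|^2$. We carry over a torus action in the same way. It is defined only off a null set. This suffices, because a Hamiltonian can be flattened along that set without changing its levels.

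There are three difficulties. First, the conjugation method changes the frequencies of the action, and with them the domain. We therefore need a whole interval of ellipsoids, each of full volume in $M$. Secondly, for a general symplectic class no degeneration is available. We then replace the ellipsoid by an infinite horn, whose cross section makes the levels partially hyperbolic. Thirdly, the flow on the horn still has other first integrals, which must be destroyed on all levels at once.

Section 2 collects the ergodic theory we need. Sections 3 and 4 prove Theorem 1.2 and the four-dimensional case of Theorem 1.1. Sections 5–7 treat all dimensions $\ge 6$. Section 8 describes the case that we do not settle.

**Note:** Ruan's flow was developed into a general source of torus actions by Harada and Kaveh [HK]. The ellipsoids of Proposition 3.1 were found by Biran and Opshtein [B, O] with a different flow. Section 4 adapts Katok's argument [K]. Lemma 5.2 is in the spirit of multiple folding [S]. Section 7 uses Brin's quadrilaterals and a degree argument as in [DW]; see also [SW].

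## 2 Background in ergodic theory

Smooth means $C^\infty$. The Hamiltonian field of $H$ is defined by $\omega(\xi_H,\cdot)=-dH$, and $\phi^t_H$ is its flow. On $\mathbb C^n$ we put $\theta_0=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\omega_0=d\theta_0$. Ellipsoids are open:
$$E(a_1,\dots,a_n)=\Big\{\sum\pi|z_j|^2/a_j<1\Big\}.$$
We say that $R$ **fills** $M$ if there is a symplectic embedding $R\to M$ whose image has full measure.

### 2.1 Exhaustions

**Definition 2.1.** A smooth function $G:R\to(0,\infty)$ is an **ergodic exhaustion** if the following hold. The sets $\{G\ge c\}$, $c>0$, are compact. The only critical value is $\max G$, and it is attained on a null set. Every regular level is connected and ergodic.

**Lemma 2.1.** *If $R$ fills $M$ and has an ergodic exhaustion $G$, then $M$ has a function $H$ as in Theorem 1.1, with the same regular levels as $G$.*

**Proof:** Let $\chi_i$ be smooth, zero on $[0,1/i]$, with positive derivative on $(1/i,\infty)$. Then $\chi_i(G)$ has compact support in $R$. If $\delta_i>0$ decrease fast enough, $\chi=\sum\delta_i\chi_i$ is smooth and $H=\sum\delta_i\chi_i(G)$ converges in $C^\infty(M)$. On the level $G=c$ we have $\xi_H=\chi'(c)\xi_G$ with $\chi'(c)>0$. ∎

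For example, a closed connected surface is filled by a disc, by Moser's theorem. This gives Theorem 1.1 in dimension two.

### 2.2 Fast convergence

Let $\mu_c$ be the normalized Liouville measure of a compact regular level $\{G=c\}$. For continuous $\varphi$ put
$$D(G,c,\varphi)=\inf_{T>0}\Big\|\frac1T\int_0^T\varphi\circ\phi_G^t\,dt-\mu_c(\varphi)\Big\|_{L^2(\mu_c)}.$$
By the mean ergodic theorem, this is the norm of the projection of $\varphi-\mu_c(\varphi)$ to the invariant functions. So the level is ergodic if $D$ vanishes for a dense sequence $\varphi_i$.

**Lemma 2.2.** *Let $J_k$ be compact intervals increasing to an open interval $J$. Let functions $G_k$, with compact regular levels over $J$, be chosen successively so that*
$$D(G_k,c,\varphi_i)<1/k\qquad(i\le k,\ c\in J_k).\tag{2.1}$$
*If each $G_{k+1}$ is chosen close enough to $G_k$ in $C^2$ near these levels, the limit is ergodic on every level over $J$.*

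**Proof:** As an infimum of continuous functions, $D$ is upper semicontinuous in $(G,c)$. So (2.1) holds on a closed neighborhood of $G_k$. Keep all later functions in that neighborhood. ∎

### 2.3 Partial hyperbolicity

Let $\Lambda$ be a compact invariant set of a flow $\phi^t$. We call the flow **bunched** on $\Lambda$ if there is a continuous invariant splitting $E^s\oplus E^c\oplus E^u$ over $\Lambda$, with $E^s$ and $E^u$ lines, and a time $t>0$, such that at every point
$$\max\big(\|d\phi^t|E^s\|,\|(d\phi^t|E^u)^{-1}\|\big)\cdot\max\big(1,\|d\phi^t|E^c\|\big)\cdot\max\big(1,\|(d\phi^t|E^c)^{-1}\|\big)<1.$$
The left side is submultiplicative along orbits, so the inequality then holds for all large $t$ in any metric. The splitting is unique. A flow that is bunched on two compact invariant sets is bunched on their union.

On a closed manifold this condition is $C^1$-open. It implies that $\phi^t$, for large $t$, is partially hyperbolic and center bunched in the sense of [BW]. The lines $E^s,E^u$ integrate uniquely to the stable and unstable foliations, whose local leaves vary continuously with the point and the flow. Write $z\sim z'$ if a finite chain of arcs of stable leaves, unstable leaves and orbits joins $z$ to $z'$.

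**Theorem 2.1** (Burns–Wilkinson [BW], Theorem 2.1 of the arXiv version). *Let $f$ be a $C^2$ partially hyperbolic, center bunched diffeomorphism of a closed manifold. Let $A$ be a measurable set that agrees up to null sets both with a union of stable leaves and with a union of unstable leaves. Then the set of Lebesgue density points of $A$ is a union of stable leaves and a union of unstable leaves.*

**Corollary 2.1.** *Take a smooth bunched volume preserving flow on a closed manifold. A measurable set contained in one $\sim$ class lies, up to a null set, in one ergodic component.*

**Proof:** Forward Birkhoff averages of continuous functions are constant on stable leaves, backward averages are constant on unstable leaves, and the two agree almost everywhere. So Theorem 2.1 applies to every invariant set. Its density points also form an invariant set, hence a union of $\sim$ classes. ∎

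**Lemma 2.3.** *Suppose two points lie on one stable leaf and their forward orbits stay within a small distance $\delta$. Then an arc of the leaf of length at most $2\delta$ joins them. The smallness required is uniform for nearby flows. The same holds for unstable leaves and backward orbits.*

**Proof:** The leafwise distance of the two orbits tends to zero. Below a fixed threshold it is at most twice the ambient distance. One unit of backward time multiplies it by a bounded factor. Use descending induction on integer times. ∎

## 3 Gradient flow and filling of projective varieties

Give $\mathbb P^m$ the Fubini–Study form obtained by reducing the sphere $\pi|x|^2=1$. Let $X\subset\mathbb P^m$ be smooth and connected, of dimension $n\geq2$ and degree $q$. By Bertini's theorem we may choose unitary coordinates $(x_0,x')$ so that $Z=X\cap\{x_0=0\}$ is a transverse, connected intersection. Consider the family
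$$\mathcal X=\{([x_0:x'],t)\in\mathbb P^m\times\mathbb C:\ (tx_0,x')\ne0,\ [tx_0:x']\in X\}.$$
For each $t$ the map $[x_0:x']\mapsto[tx_0:x']$ is transverse to $X$. So $\mathcal X$ is a complex manifold, and $t$ is a submersion on it. The fibres $X_t$ with $t\ne0$ are compact, and $X_1=X$. The limit $X_0$ is the projective cone over $Z$ with its vertex removed.

Give $\mathcal X$ the product Kähler metric. Following [R], put
$$f=\operatorname{Re}t,\qquad V=\frac{\nabla f}{|\nabla f|^2}.$$
Then $Vf=1$, and $V$ is proportional to the Hamiltonian field of $\operatorname{Im}t$. So $V$ spans the kernel of the Kähler form on $\{\operatorname{Im}t=0\}$, and its flow moves the fibres over real $t$ symplectically. A trajectory starting on $X_0$ exists for a short time. After that it lies over $t>0$, where the family is proper. The time-one map is therefore a symplectic embedding of all of $X_0$ into $X$.

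**Proposition 3.1.** *If $E'=E(a_1,\dots,a_{n-1})$ fills $Z$, then $E(a_1,\dots,a_{n-1},1)$ fills $X$.*

**Proof:** Lift the embedding $E'\to Z$ to a map $\sigma$ into the sphere $\pi|x'|^2=1$. The form $\sigma^*\theta_0-\theta_0$ is closed, hence exact. After multiplying $\sigma$ by a phase we have $\sigma^*\theta_0=\theta_0$.

For $(z,z_n)\in E(a_1,\dots,a_{n-1},1)$ put $\lambda=\sqrt{1-\pi|z_n|^2}$. The map
$$(z,z_n)\mapsto\big(z_n,\ \lambda\,\sigma(z/\lambda)\big)$$
takes values in the sphere and pulls $\theta_0$ back to $\theta_0$. It induces a symplectic embedding into $X_0$, which we compose with the flow of $V$. Since $\prod a_j=\deg Z=q$, the ellipsoid and $X$ both have volume $q/n!$. ∎

To vary the shape we use a four-dimensional result.

**Theorem 3.1** (Buse–Hind [BH, Theorem 1.3], with McDuff [M]). *If $\beta\ge1$ and $\alpha\ge(5\beta+16)^2/16\beta$, the open ellipsoid $E(1,\alpha)$ embeds symplectically in $E(\sqrt{\alpha/\beta},\sqrt{\alpha\beta})$.*

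Thus $E(a,b_1b_2/a)$ fills $E(b_1,b_2)$ for all sufficiently small $a>0$.

**Corollary 3.1.** *For all sufficiently small $a>0$, the ellipsoid $E_a=E(a,q/a,1,\dots,1)$ fills $X$.*

**Proof:** Take a flag of smooth hyperplane sections. The curve in it is filled by the disc $E(q)$. The surface is then filled by $E(q,1)$, hence by $E(a,q/a)$. Apply Proposition 3.1 another $n-2$ times. ∎

**Remark:** A closed connected symplectic four-manifold with integral class contains a connected Donaldson curve [D]. The basin of a disc of full area in that curve is an open ellipsoid of full measure [BHO, §5.1]. So Corollary 3.1 also holds for these manifolds, with $q=\int\omega^2$.

## 4 Ergodic Hamiltonian on an ellipsoid

Write $E_a=\{h_a<1\}$, where
$$h_a=\pi\Big(\frac{|z_1|^2}{a}+\frac{a|z_2|^2}{q}+|z_3|^2+\dots+|z_n|^2\Big).$$
Let $\mathbb T$ be the torus of diagonal rotations that turn $z_3,\dots,z_n$ by a common angle, and let $\mathcal A$ denote averaging over $\mathbb T$. The flow of $h_a$ is periodic for rational $a$, and dense in $\mathbb T$ for transcendental $a$.

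We use Katok's Basic Lemma [K] in the following form. Let $\{A_j\}$ and $\{B_j\}$ be finite measurable partitions of a connected symplectic manifold of finite volume, with $\operatorname{vol}A_j=\operatorname{vol}B_j$. Then a compactly supported Hamiltonian diffeomorphism $g$ makes every $\operatorname{vol}(gA_j\triangle B_j)$ as small as we wish.

**Lemma 4.1.** *Let $a$ be rational, $J\subset(0,1)$ compact, $\varphi_1,\dots,\varphi_k$ continuous and $\epsilon>0$. There is a symplectomorphism $g$, compactly supported in $E_a\setminus\{0\}$ and preserving $h_a$, such that on every level $h_a=c\in J$*
$$\|\mathcal A(\varphi_i\circ g)-\mu_c(\varphi_i)\|_{L^2(\mu_c)}<\epsilon .$$

**Proof:** Any such $g$ commutes with the circle action generated by $h_a$. So we may replace each $\varphi_i$ by its average over this circle.

Let $Z$ be the quotient of $\{h_a=1,\ z_1\cdots z_n\ne0\}$ by the circle. It is a connected symplectic manifold, the product of an open simplex and a torus. The functions $\varphi_i(\sqrt c\,z)$, $c\in J$, form an equicontinuous family. Partition $Z$ into finitely many sets $B_j$ on which all of them oscillate very little.

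The group $\mathbb T$ acts on the torus factor by translations, and the action is nontrivial because $n\ge2$. So there is a character $\vartheta:Z\to\mathbb R/\mathbb Z$ that is uniformly distributed on each orbit. Let $A_j$ be the preimages under $\vartheta$ of consecutive arcs whose lengths are the normalized volumes of the $B_j$. Take $\bar g$ from the Basic Lemma. Each of our functions, composed with $\bar g$, is $L^2$-close to a combination of the indicators of the $A_j$. The $\mathbb T$-average of that combination is a constant close to the mean of the function.

Let $F_t$ generate $\bar g$, and extend it to $\mathbb C^n\setminus\{0\}$ as a circle invariant function of degree zero. Let $\beta$ be compactly supported in $(0,1)$ and equal to $1$ near $J$. The Hamiltonian $\beta(h_a)h_aF_t$ generates a map $g$ that induces $\bar g$ on each level over $J$. ∎

**Proposition 4.1.** *There are arbitrarily small $a>0$ for which $E_a$ has an ergodic exhaustion with strictly convex levels.*

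**Proof:** Fix a small rational $a_1$ and a closed ball $\mathbb B$ containing $\overline{E_{a_1}}$ in its interior. Fix a dense sequence $\varphi_i$ in $C(\mathbb B)$ and compact intervals $J_k$ increasing to $(0,1)$. Put $\Phi_0=\mathrm{id}$. We construct rationals $a_k$ and symplectomorphisms $\Phi_k$, and set $H_k=h_{a_{k+1}}\circ\Phi_k$.

Given $a_k$ and $\Phi_{k-1}$, apply Lemma 4.1 to $a_k$, $J_k$, $\epsilon=1/k$ and the functions $\varphi_i\circ\Phi_{k-1}^{-1}$, $i\le k$. Call the result $g_k$, and put $\Phi_k=g_k^{-1}\circ\Phi_{k-1}$.

For transcendental $a'$, the number $D(h_{a'}\circ\Phi_k,c,\varphi_i)$ is the $L^2$ distance of $\mathcal A(\varphi_i\circ\Phi_k^{-1})$ from its mean on $\{h_{a'}=c\}$. That distance is continuous in $(a',c)$. So for transcendental $a'$ near $a_k$, the function $h_{a'}\circ\Phi_k$ satisfies (2.1). By openness so does $H_k$, for a rational $a_{k+1}$ arbitrarily close to $a_k$.

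Since $g_k$ preserves $h_{a_k}$,
$$H_k-H_{k-1}=(h_{a_{k+1}}-h_{a_k})\circ\Phi_k .$$
We can therefore choose the $a_k$ to converge so fast, to a limit $a$, that:

1. $H_k$ converges in $C^\infty(\mathbb B)$ to a function $H$, and Lemma 2.2 applies;
2. $H$ is so $C^2$-close to $h_{a_1}$ that its Hessian is positive definite;
3. $\overline{E_a}$ lies in the interior of $\mathbb B$, and $E_a$ contains the support of every $g_k$.

Outside $E_a$ all $\Phi_k$ are the identity, so $H=h_a$ there. Also $H(0)=0$ and $dH(0)=0$. By convexity, $\{H<1\}=E_a$ and the origin is the only critical point. So $1-H$ is the required exhaustion. ∎

By Kodaira's embedding theorem and Moser's theorem, a rational Kähler form becomes a Fubini–Study form after scaling. Corollary 3.1, Proposition 4.1 and Lemma 2.1 now prove **Theorem 1.2**. With the remark in Section 3, they also prove **Theorem 1.1 in dimension four**.

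## 5 Filling of a general symplectic manifold

In Sections 5–7, $M$ is any closed connected symplectic manifold of dimension $2n\ge6$.

The closed non-orientable surface $\Sigma$ of Euler characteristic $-4$ has a Lagrangian embedding in $\mathbb C^2$ [G]. Give $\Sigma$ a hyperbolic metric. By Weinstein's theorem and scaling, we may regard $\{|p|<2\}\subset T^*\Sigma$ as an open subset of $\mathbb C^2$. Put
$$Q=\{(z,z')\in T^*\Sigma\times\mathbb C^{n-3}:\ |p(z)|^2+|z'|^2<1\}\subset\mathbb C^{n-1}.$$

A **profile** is a smooth positive function $r$ on an interval $(-r_0,b)$, $b\le\infty$. It must equal $\sqrt{r_0^2-u^2}$ for $u\le r_0/2$, have negative derivative for $u>0$, and tend to $0$ at $b$. For $w=u+iu'\in\mathbb C$ put $v(w)=r(u)^2-u'^2$. The **horn** with profile $r$ is
$$R_r=\{(w,\sqrt{v(w)}\,\zeta):\ v(w)>0,\ \zeta\in Q\}\subset\mathbb C^n .$$
It lies within distance $Cr(u)$ of the $u$-axis, and its volume is a constant times $\int r^{2n-1}du$. If $b<\infty$, its closure is compact and its boundary is null.

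**Lemma 5.1.** *Let $j$ embed a closed segment of the $u$-axis in a symplectic $2n$-manifold. Suppose $j$ has been extended symplectically near both endpoints. Then these germs and $j$ extend to a symplectic embedding of a neighborhood of the segment.*

**Proof:** The group $Sp(2n)$ is transitive on nonzero vectors, with connected stabilizer. So there is a smooth extension, equal to the given ones near the ends, whose derivative is symplectic along the segment. The difference of the two symplectic forms vanishes along the segment and near its ends. The homotopy formula in the normal directions gives a primitive with the same vanishing. Apply Moser's argument. ∎

**Lemma 5.2.** *There is $\kappa>0$ such that, for every even $m$, the tube $[0,m^{2n-1}]\times B^{2n-1}(\kappa/m)$ embeds symplectically in*
$$[0,1]\times\big[-\tfrac1{2m},\,1-\tfrac1{2m}\big]^{2n-1}.$$
*The embedding is the identity near $u=0$. Near the other end it is a translation along the $u$-axis, and that end goes to $u=1$.*

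Here $B^{2n-1}(\rho)$ is the ball of radius $\rho$ orthogonal to the axis. The volume of the tube does not depend on $m$.

**Proof:** For each signed coordinate direction, fix a unitary map taking the positive $u$-direction to it, with the identity for the positive $u$-direction itself. For each ordered pair of distinct faces of the unit cube, Lemma 5.1 gives a tube $[0,1]\times B^{2n-1}(\kappa)$ through the cube, joining the centers of the two faces. We prescribe its end germs by the fixed unitary maps. One $\kappa$ serves for these finitely many patterns.

Divide the box into $m^{2n}$ cubes of side $1/m$. Traverse the first $u$-layer of cubes by a path that starts on the axis and visits each cube once. Traverse the second layer by the reversed path, and continue alternately. Since $m$ is even, the path ends on the axis. Insert the scaled patterns along it. ∎

**Proposition 5.1.** *Some horn $R_r$ with $b=\infty$ fills $M$.*

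**Proof:** Start with $r=\sqrt{r_0^2-u^2}$, for small $r_0$, in a Darboux chart. Suppose inductively that $r$ is a profile with $b<\infty$, and that $\iota$ is a symplectic embedding of a neighborhood of $A=\overline{R_r}$. Put $U=M\setminus\iota(A)$.

Retracting $\overline Q$ to $\Sigma$ deforms $A$ to a compact set of dimension at most $4<2n-1$. So $\check H^{2n-1}(A)=0$, and $U$ is connected by duality.

Choose finitely many disjoint closed Darboux cubes in $U$, with a common side $\ell$, that cover half its volume. Continue the image of the $u$-axis from the tip $\iota(b,0)$ by an embedded arc in $U$. Let the arc run along one edge of each cube in the $u$-direction of its chart, straight for a short distance before and after, and let it miss the cubes otherwise. Lemma 5.1 extends $\iota$ along this arc, in agreement with the charts near those edges.

For large even $m$, replace the passage along each edge by the tube of Lemma 5.2, scaled by $\ell$. This gives an embedding of a neighborhood of $A$ together with a long tube of radius $\kappa\ell/m$. It agrees with $\iota$ near $A$.

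Choose a new profile $\tilde r\ge r$ that differs from $r$ only beyond a point very close to $b$. Make it small enough that the closed horn lies in the domain of the new embedding, and comparable to $\kappa\ell/m$ along the inserted tubes. The volume of the horn grows by at least $\kappa_1\operatorname{vol}U$, where $\kappa_1>0$ depends only on $n$ and $Q$.

Iterate, taking $m$ so large that the lengths tend to infinity and the new radii tend to zero. The profiles stabilize on bounded intervals, and the embeddings stabilize near each point of the limiting horn. The uncovered volume tends to zero geometrically. ∎

## 6 Partially hyperbolic energy levels

Identify the horn $R$ of Proposition 5.1 with its image in $M$. Define
$$G\big(w,\sqrt v\,(z,z')\big)=v(w)\,\big(1-|p(z)|^2-|z'|^2\big).$$
The sets $\{G\ge c\}$ are compact. The only critical value is $r_0^2$, attained on a copy of $\Sigma$. It remains to make the regular levels ergodic.

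### 6.1 Product coordinates

Let $Y$ be the unit cotangent bundle of $\Sigma$, with contact form $\alpha$. Let $\xi$ generate its geodesic flow $\phi^t$. Write $Y=\tilde Y/\Gamma$, where $\tilde Y$ is the unit cotangent bundle of the hyperbolic plane and $\Gamma=\pi_1\Sigma$. Put $R^*=R\setminus\{p=0\}$, with its projection $\mathrm{pr}:R^*\to Y$.

On the $\Gamma$-cover of $\{|p|<1\}$, the form $\theta_0$ differs from the canonical form $|p|\alpha$ by an exact form $dh$. Hence
$$\omega=\omega_0(w)+dv\wedge dh+d(v|p|\alpha)+d\big(v\,\theta_0(z')\big).$$
Put $S=v|p|$ and
$$x=(x_1,x')=\big(\phi_v^{\pm h}(w),\ \sqrt v\,z'\big)\in\mathbb C^{n-2}.$$
Choose the sign so that $\omega_0(x_1)=\omega_0(w)+dv\wedge dh$. Since $v(x_1)=v(w)$, we get
$$\omega=d(S\alpha)+\omega_0(x),\qquad G=\varrho-S^2/v,\qquad\text{where }\varrho=v(x_1)-|x'|^2 .$$
An element $\tau\in\Gamma$ acts on $x_1$ by $\phi_v^{\eta(\tau)}$, for a homomorphism $\eta:\Gamma\to\mathbb R$. It fixes $S$ and $x'$.

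For $0<c<r_0^2$, the part $\mathcal E_c$ of the level $G=c$ that lies in $R^*$ is the graph of $S_c=\sqrt{v(\varrho-c)}$ over
$$(\tilde Y\times F_c)/\Gamma,\qquad F_c=\{\varrho>c\}.$$
It is connected and dense in the level, and it has full measure there. It is exhausted by the compact sets $\Lambda_{c,s}=\{\varrho\ge c+s\}$, $s>0$.

Let $L\in C_c^\infty(R^*)$. Let $\Theta_L$ be the map that adds $L$ to the coordinate $S$. Whenever $\Theta_L$ is a diffeomorphism of $R^*$, put $G_L=G\circ\Theta_L^{-1}$. We identify the levels of $G_L$ with those of $G$ by $\Theta_L$.

On $\mathcal E_c$ the symplectic form then becomes $\Omega=d(P\alpha)+\omega_0(x)$, with $P=S_c+L$. The field that spans $\ker\Omega$ and has $\alpha=1$ is
$$\mathcal V_L=\xi+\nu-\xi_P.\tag{6.1}$$
Here $\xi_P$ is taken in the variable $x$, and $\nu\in\ker\alpha\subset TY$ is determined by $P\,d\alpha(\nu,\cdot)=dP$ on $\ker\alpha$. The field $\mathcal V_L$ preserves the volume form $\alpha\wedge\Omega^{n-1}$, a constant multiple of $P\,\alpha\wedge d\alpha\wedge\omega_0^{n-2}$. It is a time change of the flow of $G_L$, so it has the same invariant sets.

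For $L=0$ the flow is the product $\phi^t\times\psi^t$ on the cover, where $\psi^t$ is the flow of $-\xi_{S_c}$. It preserves $v$ and $|x'|$, hence $\varrho$. By a **horocycle** in $\mathcal E_c$ we mean a horocycle of $\tilde Y$ with $x$ held constant.

**Lemma 6.1.** *The flow of $\mathcal V_0$ scales the stable and unstable horocycle directions by $e^{-t}$ and $e^{t}$. On $E^c=\mathbb R\xi\oplus TF_c$ its derivative is $O(1+|t|)$, uniformly on $\Lambda_{c,s}$. In particular it is bunched there.*

**Proof:** The first statement is the corresponding property of $\phi^t$.

The orbits of $\xi_v$ are closed. Their period is smooth, and it is constant near $w=0$. So $d\phi_v^t=O(1+|t|)$ on compact sets. The map $\psi^t$ applies the flow of $v$ and a rotation of $x'$, for times equal to $t$ multiplied by smooth conserved functions. Returning to a compact fundamental domain uses an element $\tau$ of word length $O(1+|t|)$, so $\eta(\tau)=O(1+|t|)$. The estimate follows. ∎

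### 6.2 Closing up a level

**Lemma 6.2.** *Suppose $L$ vanishes on $\mathcal E_c\setminus\Lambda_{c,s}$ and $\mathcal V_L$ is bunched on $\Lambda_{c,s}$. For any $0<s'<s$, the flow on $\Lambda_{c,s'}$ extends to a smooth bunched volume preserving flow on a closed manifold. Locally, the extension can be chosen to depend continuously on $(c,L)$.*

**Proof:** Let $\beta$ be a function of $\varrho$ with values in $[0,1]$. Take it equal to $1$ near $\{\varrho\ge c+s'\}$ and to $0$ on $\{\varrho\le c+s'/2\}$. Place its support in a large flat torus $\hat F$, and let $\Gamma$ act on $\hat F$ through the flow of $\beta\xi_v$.

On $(\tilde Y\times\hat F)/\Gamma$, extend $\mathcal V_L$ by $\xi-\beta\xi_{S_c}$, and extend the density $P$ by $\beta S_c+1-\beta$. The fields $\beta\xi_v$ and $\beta\xi_{S_c}$ commute, are divergence free, and preserve this density. So we obtain a volume preserving flow.

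The proof of Lemma 6.1 shows that this flow is bunched on the closure of the complement of $\Lambda_{c,s}$. Hence it is bunched everywhere. The same $\beta$ serves for nearby $c$. ∎

For such $L$, the two foliations and the relation $\sim$ are thus defined on all of $\mathcal E_c$. Outside $\Lambda_{c,s}$ the leaves are horocycles. Therefore $\Lambda_{c,s}$ is a union of $\sim$ classes.

## 7 Accessibility and the ergodic hypothesis

### 7.1 Quadrilaterals

Fix a closed orbit $\gamma$ of $\phi^t$, a point $y_0\in\gamma$, and an orbit $o$ homoclinic to $\gamma$. Let $W$ be a thin closed strip made of stable horocycle arcs of a fixed length centered on $\gamma$. The set $K=\gamma\cup o\cup W$ is compact and forward invariant.

**Lemma 7.1.** *Let $\mathcal O$ be a neighborhood of $K$, and let $\delta>0$. There are infinitely many orbits $o'\subset\mathcal O$, homoclinic to $\gamma$, for each of which there is a chain of horocycle arcs*
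$$y_0\xrightarrow{\,u\,}y_1\xrightarrow{\,s\,}y_2\xrightarrow{\,u\,}y_3\xrightarrow{\,s\,}\phi^{A}(y_0)$$
*of lengths less than $\delta$, with $y_1,y_3\in o$, $y_2\in o'\setminus K$ and $0<|A|<\delta$.*

**Proof:** The orbit $o$ meets the unstable and stable horocycles of $y_0$ at points $y_1\ne y_0$ and $y_3'\ne y_0$ arbitrarily near $y_0$. Local product structure gives $y_2$ and $y_3=\phi^A(y_3')$. Up to sign, $A$ is the $d\alpha$-area of the quadrilateral, which is not zero.

The orbit $o'$ of $y_2$ follows that of $y_1$ in the future and that of $y_3$ in the past. So it is homoclinic to $\gamma$, and it lies in any given neighborhood of $\gamma\cup o$ once the quadrilateral is small. Near $y_0$, the set $K$ lies in the local weak stable and weak unstable leaves of $y_0$. The point $y_2$ lies in neither. Shrinking the quadrilateral therefore gives infinitely many different orbits. ∎

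### 7.2 Admissible perturbations

Fix a lift of $y_0$, and identify $F_c$ with $\{y_0\}\times F_c\subset\mathcal E_c$.

**Definition 7.1.** A function $L\in C_c^\infty(R^*)$ is **admissible** if:

(A1) $\Theta_L$ is a diffeomorphism, and $\mathrm{pr}(\operatorname{supp}L)$ is disjoint from $K$;

(A2) $\mathcal V_L$ is bunched on $\Lambda_{c,s}$ for every $c$ and all small $s$;

(A3) for every $c$, every point of $\mathcal E_c$ is equivalent to a point of $F_c$.

The function $L=0$ is admissible, because the two horocycle subgroups generate $PSL_2(\mathbb R)$.

**Lemma 7.2.** *Assume (A1) and (A2). If the forward orbit of a point misses $\operatorname{supp}L$, then $E^s$ and $E^s\oplus E^c$ at that point are the same as for $\mathcal V_0$. A stable horocycle arc made of such points lies in a stable leaf. The corresponding statements hold for backward orbits.*

**Proof:** Along this orbit the two flows have the same derivative. By Lemma 6.1, only the stable horocycle direction decays exponentially, so it is $E^s$. Vectors in the unperturbed $E^s\oplus E^c$ grow at most linearly, so they have no component in the perturbed $E^u$. The statement about arcs follows from unique integrability. ∎

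In particular, the hypersurface $\mathrm{pr}^{-1}(W)\cap\mathcal E_c$ is transverse to $E^u$. We define a map $\Pi$ from a neighborhood of $F_c$ to $F_c$ in three steps. Follow the unstable leaf to this hypersurface. Then follow the stable horocycle to $\mathrm{pr}^{-1}(\gamma)$. Then follow the flow to $F_c$. The map $\Pi$ is continuous and is the identity on $F_c$. It satisfies
$$\Pi(z)\sim z,\qquad d(\Pi(z),z)\le C\,d(z,F_c).\tag{7.1}$$
Near a compact part of $F_c$, its domain and the constant $C$ are uniform under small changes of $c$ and $L$ that preserve (A1).

**Lemma 7.3.** *Let $L$ be admissible. Let $L'$ satisfy (A1), with $L'-L$ supported in a given compact set and sufficiently $C^2$-small. Then $L'$ is admissible. Moreover, suppose $L$ vanishes outside $\Lambda_{c,s}$ for all $c$ in a compact interval. If $L'$ is close enough, then for these $c$ every point of $\Lambda_{c,s}$ is $L'$-equivalent to a point of $F_c\cap\Lambda_{c,s/2}$.*

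**Proof:** Condition (A2) persists by Lemma 6.2 and openness of bunching.

Suppose a chain joins $z$ to $F_c$. After a small change of $z$, $c$ and $L$, there is a nearby chain, and it ends in the domain of $\Pi$. So it can be completed to end on $F_c$, near the old endpoint. Compactness now gives the last statement, and it gives (A3) on a union of sets $\Lambda_{c,s}$ that contains both supports. Outside that union the flow and the leaves are those of $\mathcal V_0$. ∎

**Proposition 7.1.** *Let $L$ be admissible, $J\subset(0,r_0^2)$ a compact interval, and $s>0$. There are admissible functions $L'$, converging to $L$ in $C^\infty$ with supports in a fixed compact set, such that for every $c\in J$ the set $\Lambda_{c,s}$ lies in one $\sim$ class of $\mathcal V_{L'}$.*

**Proof:** Decrease $s$ so that $L$ vanishes outside $\Lambda_{c,s}$ for $c\in J$. By Lemma 7.3, it is enough to put the connected set $F_c'=\{\varrho\ge c+s/2\}\subset F_c$ in one class.

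Put $N=2n-4$, and let $e_1,\dots,e_N$ be the standard basis of the $x$-space. Choose $\rho>0$ so that the cube of half side $3\rho$ about any point of $F_c'$ lies in $\{\varrho>c+s/4\}$, for all $c\in J$. We will show that each $x_0\in F_c'$ is equivalent to every point of
$$x_0+[\rho/4,\,3\rho/4]^N.\tag{7.2}$$
Nearby points $x_0$ have overlapping cubes (7.2), so this proves the proposition.

We choose a small $\delta$, and then $\epsilon\le\delta$ sufficiently small. The implied constants below do not depend on $\delta$, $\epsilon$ or $c\in J$.

*Step 1. The perturbation.* Take a neighborhood $\mathcal O$ of $K$ disjoint from $\mathrm{pr}(\operatorname{supp}L)$. Take $N$ quadrilaterals from Lemma 7.1 with distinct orbits $o_1,\dots,o_N$, and call their time shifts $A_i$.

On $o_i$ choose a segment of length less than $\delta$, disjoint from $K$, just ahead of the vertex $y_2$. Choose $\beta_i\ge0$ supported in a thin flow box around that segment. The boxes are to be disjoint, contained in $\mathcal O$, and disjoint from $K$. The $i$-th box is to meet $o_1\cup\dots\cup o_N$ only in its own segment. We also require
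$$\int_{o_i}\beta_i\,dt=1,\qquad d\beta_i|_{\ker\alpha}=0\ \text{ along }o_i .$$

Let $l_i$ be the linear function with $\xi_{l_i}=e_i$. Let $\chi(c,x)$ be a cutoff with compact support in $\{0<c<r_0^2,\ \varrho>c\}$, equal to $1$ where $c\in J$ and $\varrho\ge c+s/4$. Over the lifts of the boxes near $y_0$, put
$$L'=L+\epsilon\sum_i\beta_i(y)\,\chi(c,x)\,l_i(x).$$
For small $\epsilon$ this is admissible, by Lemma 7.3.

By (6.1), the set $\mathrm{pr}^{-1}(o_i)$ is invariant. On it, wherever $\chi=1$ locally,
$$\mathcal V_{L'}=\xi-\xi_{S_c}-\epsilon\beta_ie_i .$$

*Step 2. Going around a quadrilateral.* Start at $(y_0,x)$, with $x$ within $2\rho$ of $x_0$ in each coordinate, and use the $i$-th quadrilateral. Let $x_2$ be the point for which the perturbed orbit of $(y_2,x_2)$ coincides with the unperturbed orbit of $(y_2,x)$ after both have crossed the box. The crossing is completed in time $O(\delta)$, and $d\psi^t=I+O(\delta)$ during that time. So
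$$x_2=x+\epsilon e_i+O(\epsilon\delta).$$
We claim that there is a chain
$$(y_0,x)\xrightarrow{u}(y_1,x)\xrightarrow{s}(y_2,x_2)\xrightarrow{u}(y_3,x_2)\xrightarrow{s}(\phi^{A_i}y_0,x_2)\xrightarrow{\text{flow}}(y_0,\psi^{-A_i}x_2).$$

Consider the second leg. After the box is crossed, the two orbits are unperturbed orbits joined by a stable horocycle arc. Eventually this arc stays near $\mathrm{pr}^{-1}(\gamma)$, away from $\operatorname{supp}L'$. By Lemma 7.2 the two points lie on one stable leaf. Their forward orbits stay $O(\delta)$-close, so by Lemma 2.3 the leg has length $O(\delta)$.

The same argument applies to the other three legs. There the relevant half orbits lie over $\gamma$, over $o$, or over the part of $o_i$ behind $y_2$, so they never meet $\operatorname{supp}L'$. This proves the claim.

The chain depends continuously on $x$. Apply $\Pi$ to it, and use (7.1). We obtain a path in $F_c$ from $x$ to $g_i(x)=\psi^{-A_i}x_2$. The path has diameter $O(\delta)$, depends continuously on $x$, and lies in the class of $x$.

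*Step 3. Cancelling the time shift.* Now choose one more quadrilateral. Take its orbit disjoint from $\mathrm{pr}(\operatorname{supp}L')$, and its shift with $0<|A_0|\le\epsilon\delta$. Step 2 gives paths of the same kind from $x$ to $\psi^{-A_0}x$. Reversing them gives paths from $x$ to $\psi^{A_0}x$.

Choose an integer $m_i$ with $|A_i+m_iA_0|\le|A_0|$, and follow $g_i$ by $|m_i|$ of these paths. Their endpoints have the form $\psi^tx_2$ with $|t|=O(\delta)$. So the combined path still has diameter $O(\delta)$. It ends at
$$\tilde g_i(x)=x+\epsilon e_i+O(\epsilon\delta).$$

*Step 4. The degree argument.* Traverse the paths for $\tilde g_i$ one after another, each during a parameter interval of length $\epsilon$. For $0\le t\le\rho$ this gives a continuous map with
$$\Psi_i(t,x)\sim x,\qquad \Psi_i(t,x)=x+te_i+O(\delta).$$
The estimate holds because there are $O(1/\epsilon)$ complete steps, each with error $O(\epsilon\delta)$, and one incomplete step. Put
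$$\Psi(t_1,\dots,t_N)=\Psi_N\big(t_N,\cdots\Psi_1(t_1,x_0)\cdots\big).$$
For small $\delta$, all the points involved stay within $2\rho$ of $x_0$ in each coordinate, and $|\Psi(t)-x_0-t|<\rho/4$ on $[0,\rho]^N$. By Brouwer's theorem, the image of $\Psi$ contains the cube (7.2). This image lies in the class of $x_0$. ∎

### 7.3 Passing to the limit

**Theorem 7.1.** *The horn $R$ has an ergodic exhaustion.*

**Proof:** Fix a dense sequence $\varphi_i$ in $C(M)$, and compact intervals $J_k$ increasing to $(0,r_0^2)$. Put $L_0=0$.

Given an admissible $L_{k-1}$ and a number $\delta_k>0$, choose $s$ so that $\Lambda_{c,s}$ has normalized Liouville measure greater than $1-\delta_k$ for all $c\in J_k$. This remains true after a small change of $L_{k-1}$. Proposition 7.1 gives an admissible $L_k$, as close to $L_{k-1}$ as we wish, for which each of these sets lies in one class.

By Lemma 6.2 and Corollary 2.1, each level of $G_{L_k}$ over $J_k$ has an ergodic component of measure greater than $1-\delta_k$. Therefore
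$$D(G_{L_k},c,\varphi)=O\big(\sqrt{\delta_k}\,\|\varphi\|_\infty\big).$$
For small $\delta_k$ this gives (2.1).

Choose the increments so small that Lemma 2.2 applies, and that the maps $\Theta_{L_k}$, extended by the identity, converge in $C^\infty(M)$ to a diffeomorphism $\Theta$. It is the identity outside $R^*$, so it preserves $R$. The function $G\circ\Theta^{-1}$ has compact superlevel sets and connected regular levels. Its only critical value is $r_0^2$, attained on a null set. All its regular levels are ergodic by Lemma 2.2. ∎

Proposition 5.1, Theorem 7.1 and Lemma 2.1 prove **Theorem 1.1 in dimension at least six**. The other dimensions were treated in Sections 2 and 4. The statement about first integrals follows by disintegrating the volume along the levels.

## 8 The remaining case

We have not settled the case of four-manifolds whose symplectic class is not proportional to a rational one. The horn of Section 5 needs dimension at least six.

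The argument of Section 4 would apply to such a manifold if one open ellipsoid filled it. Edtmair [E] proves that closed ellipsoids of a fixed thin shape fill any closed connected symplectic four-manifold up to arbitrarily small volume, and he leaves the embedding of the open ellipsoid as a question. Our construction needs nested levels, so the approximate statement is not enough.

**Conjecture.** *Theorem 1.1 holds for every closed connected symplectic four-manifold.*

## References

[AK] D. V. Anosov, A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, *Trans. Moscow Math. Soc.* 23 (1970).

[B] P. Biran, Lagrangian barriers and symplectic embeddings, *Geom. Funct. Anal.* 11 (2001).

[BH] O. Buse, R. Hind, Ellipsoid embeddings and symplectic packing stability, *Compositio Math.* 149 (2013), arXiv:1112.1149.

[BHO] O. Buse, R. Hind, E. Opshtein, Packing stability for symplectic 4-manifolds, arXiv:1404.4183.

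[BW] K. Burns, A. Wilkinson, On the ergodicity of partially hyperbolic systems, *Ann. of Math.* 171 (2010), arXiv:math/0510234.

[D] S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, *J. Differential Geom.* 44 (1996).

[DW] D. Dolgopyat, A. Wilkinson, Stable accessibility is $C^1$ dense, *Astérisque* 287 (2003).

[E] O. Edtmair, Packing stability and the subleading asymptotics of symplectic Weyl laws, arXiv:2509.15390.

[G] A. Givental, Lagrangian imbeddings of surfaces and unfolded Whitney umbrella, *Funct. Anal. Appl.* 20 (1986).

[HK] M. Harada, K. Kaveh, Integrable systems, toric degenerations and Okounkov bodies, *Invent. Math.* 202 (2015).

[HPT] H. Hu, Ya. Pesin, A. Talitskaya, Every compact manifold carries a hyperbolic Bernoulli flow, in *Modern Dynamical Systems and Applications*, Cambridge, 2004.

[K] A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, *Math. USSR Izv.* 7 (1973).

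[LS] F. Le Roux, S. Seyfaddini, The Anosov–Katok method and pseudo-rotations in symplectic dynamics, arXiv:2010.06237.

[M] D. McDuff, The Hofer conjecture on embedding symplectic ellipsoids, *J. Differential Geom.* 88 (2011).

[MM] L. Markus, K. Meyer, Generic Hamiltonian dynamical systems are neither integrable nor ergodic, *Mem. Amer. Math. Soc.* 144 (1974).

[NP] M. Nassiri, E. Pujals, Robust transitivity in Hamiltonian dynamics, arXiv:1108.6012.

[O] E. Opshtein, Maximal symplectic packings in $\mathbb P^2$, *Compositio Math.* 143 (2007).

[P] J. Paradela, Non-local ergodic measures in symplectic dynamics, arXiv:2611.27429.

[R] W.-D. Ruan, Lagrangian torus fibration and mirror symmetry of Calabi-Yau hypersurface in toric variety, arXiv preprint, July 2000.

[S] F. Schlenk, *Embedding Problems in Symplectic Geometry*, de Gruyter, 2005.

[SW] M. Shub, A. Wilkinson, Stably ergodic approximation: two examples, *Ergodic Theory Dynam. Systems* 20 (2000).
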